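\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\MTW}{\mathsf{MTW}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}

\begin{document}
\title[Unique continuation and optimal transport]{Unique continuation on manifolds with continuous optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak MTW condition is necessary for the continuity of optimal maps on a
Riemannian manifold. We prove that this differential inequality forces unique
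continuation properties usually reserved for real analytic metrics, and that it
does so from a finite jet. On a complete manifold satisfying the condition, if
the metric agrees to a universal finite order at one point with a product, or
with an irreducible symmetric space of higher rank, then the universal cover is
a product, or is that symmetric space. A Jacobi field which is parallel on an
interval integrates to a complete flat. On a closed manifold, a single geodesic
segment with zero Ricci curvature splits a line off the universal cover. In
particular, optimal transport can be discontinuous for the nonnegatively curved
metrics of Cheeger and Grove--Ziller, and for every invariant metric on an
infinite family of simply connected cohomogeneity one manifolds which admit
invariant metrics of nonnegative curvature.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the question of which Riemannian metrics admit a regularity
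theory for optimal transport. Throughout, $(M,g)$ is a smooth, connected,
complete Riemannian manifold of dimension $n\geq2$, with universal cover
$\tilde M$ and cost $c=\dist^{2}/2$. When $M$ is closed, two smooth positive
probability densities are related by a unique optimal map \cite{Mc}.

The regularity of this map is governed by the fourth order tensor of Ma,
Trudinger and Wang \cite{MTW, TW}, recalled in Section~\ref{SS:MTW}. Assuming
that the tensor is strictly positive and that the maps stay away from the cut
locus, Kim, Streets and Warren \cite{KSW} obtained the optimal map as the smooth
limit of a parabolic flow. In the other direction, Loeper \cite{Lo} showed that
if the weak condition $\MTW(0)$ fails, then some pair of smooth positive
densities has a discontinuous optimal map (see also \cite[Chapter 12]{Vi} and
\cite{FRV1}). According to the recent preprints \cite{OA1, OA2}, $\MTW(0)$ on a
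closed manifold also implies that the injectivity domains are convex and that
optimal maps between such densities are H\"older continuous. The question above
thus leads to a geometric one: what does $\MTW(0)$ say about the metric?

The condition implies nonnegative sectional curvature \cite{Lo}, and Kim
\cite{Km} showed that it is strictly stronger. It holds for nearly round spheres
\cite{FRV2}, for products of round spheres \cite{KM, FKM}, and for biquotients
of compact Lie groups with bi-invariant metrics \cite{LPZ}. The first class is
open, so nothing rigid can be expected there. The other examples typically have
planes of zero curvature. Nonnegative curvature leaves much freedom in the
presence of such planes, and the gluing constructions of Cheeger \cite{Ch} and
Grove and Ziller \cite{GZ} rely on it. The behavior of $\MTW(0)$ at zero
curvature has been studied in two works close to ours. Lee \cite{Lee} derived
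pointwise necessary conditions on the derivatives of the curvature tensor at a
plane of zero curvature. Lebedeva \cite{Le} proved that a complete manifold with
a flat open subset is flat, under the stronger hypothesis of nonnegative
cross-curvature.

We show that under $\MTW(0)$ alone, zero curvature propagates from a finite jet
at one point. By a \emph{flat} we mean a totally geodesic isometric immersion of
the whole Euclidean plane. Skew-symmetric endomorphisms act on tensors as
derivations.

\begin{theorem}[Unique continuation under the weak MTW condition]\label{main}
There is an integer $N$, independent of the manifold and of its dimension, with
the following properties. Let $(M,g)$ be complete and satisfy $\MTW(0)$. Let
$o\in M$, and let $\gamma$ be a unit speed geodesic with $\gamma(0)=o$.
\begin{itemize}
\item[(1)] Let $E$ be a parallel unit field along $\gamma$, orthogonal to
$\dot\gamma$. If $\sec(\dot\gamma,E)=O(t^{N})$ as $t\downarrow0$, then the
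restriction of $\exp_{o}$ to the plane spanned by $\dot\gamma(0)$ and $E(0)$ is
a flat. In particular, a Jacobi field which is parallel on an interval is
parallel on $\R$.
\item[(2)] Let $P$ be a symmetric $k$-tensor on $T_{o}M$ which is annihilated by
all the endomorphisms
\[
(\nabla^{j}_{Z_{1},\dots,Z_{j}}R)(X,Y),\qquad X,Y,Z_{i}\in T_{o}M,\quad 0\leq j\leq N+4k.
\]
Then $P$, placed at a lift of $o$, extends to a parallel tensor field on
$\tilde M$.
\item[(3)] Suppose that the sectional curvature is bounded, as it is when $M$ is
closed. If $\Ric(\dot\gamma,\dot\gamma)=O(t^{N})$ as $t\downarrow0$, then
$\tilde M$ is isometric to a product $\R\times M'$.
\end{itemize}
\end{theorem}

\begin{remark}
For a real analytic metric, the holonomy algebra is determined by the full
Taylor series of the metric at a point \cite[Section II.10]{KN}. Part (2) is a
counterpart for smooth metrics, with a bound on the number of derivatives
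needed. Part (3) has the conclusion of the Cheeger--Gromoll theorem \cite{CG},
but no geodesic is assumed to be a line. All three parts fail if $\MTW(0)$ is
replaced by nonnegative curvature, as one sees on a smooth closed convex surface
with a planar face.
\end{remark}

The first application is that products and symmetric spaces of higher rank can
be recognized at a single point.

\begin{corollary}[Finite jet rigidity]\label{C:jet}
Let $(M,g)$ be complete and satisfy $\MTW(0)$. Suppose that in some chart $g$ has
the same $(N+34)$-jet at $o$ as a metric $g_{0}$.
\begin{itemize}
\item[(1)] If $g_{0}$ is a Riemannian product, then $\tilde M$ is a Riemannian
product with factors of the same dimensions.
\item[(2)] Suppose that $g_{0}$ is locally isometric to a simply connected
symmetric space $S$, all of whose nonflat de Rham factors have rank at least
two. Then $\tilde M$ is isometric to $S$.
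\end{itemize}
\end{corollary}

The case $S=\R^{n}$ contains the theorem of Lebedeva quoted above. For another
example, a bi-invariant metric on $SU(3)$ cannot be changed away from a small
ball, except to an isometric metric, without losing the continuity of optimal
maps. The change is not assumed to be small.

\begin{remark}
The rank assumption is needed, since small perturbations of the round sphere,
supported anywhere, satisfy $\MTW(0)$ \cite{FRV2}. The $2$-jet does not suffice
either. Let $S=G/H$ be compact and irreducible, and let $g_{t}$, $t>0$, be its
Cheeger deformation along $H$. This is a biquotient metric, so it satisfies
$\MTW(0)$ \cite{LPZ}. Distances from $o=eH$ are unchanged, while by O'Neill's
formula the curvature tensor at $o$ is multiplied by $1+3t$. Thus $(1+3t)g_{t}$
has the same $2$-jet at $o$ as $S$ in normal coordinates, and has larger
diameter.
\end{remark}

The second application is to the known constructions of nonnegative curvature.

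\begin{corollary}\label{C:fail}
In each of the following cases the closed manifold $(M,g)$ violates $\MTW(0)$.
Hence there are smooth positive densities whose optimal map is discontinuous, and
for which the flow of \cite{KSW} cannot converge smoothly to the optimal
potential.
\begin{itemize}
\item[(1)] $\pi_{1}(M)$ is finite and the Ricci tensor is degenerate on a
nonempty open set.
\item[(2)] $\pi_{1}(M)$ is finite and $g$ is one of the glued metrics of Cheeger
\cite{Ch}, Grove and Ziller \cite{GZ}, or Goette, Kerin and Shankar \cite{GKS}.
This includes their metrics on exotic $7$-spheres.
\item[(3)] $M$ is one of the simply connected cohomogeneity one $7$-manifolds
$Q_{(p_{-},q_{-}),(p_{+},q_{+})}$ of \cite[Theorem C]{VZ}, not of type $Q_{k}$,
and $g$ is an arbitrary $SO(4)$-invariant metric.
\end{itemize}
\end{corollary}

\begin{remark}
The manifolds in (3) carry invariant metrics of nonnegative curvature \cite{GZ}.
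We do not decide whether they carry non-invariant metrics satisfying $\MTW(0)$.
We also leave open the best value of $N$; the proof gives a computable but large
one.
\end{remark}

The proof begins with an elementary observation. The MTW condition makes a
certain function convex along lines in the tangent space, and the Gauss lemma
makes it vanish at the point of the line nearest to the origin. As a result, the
curvature along a geodesic segment controls the curvature in the disc having that
segment as a diameter. Discs built on the chords of a given disc reach beyond it.
This leads to a doubling inequality with an absolute constant, and doubling gives
unique continuation, as it does for elliptic equations \cite{GL}. To pass from
planes to tensors, we carry the polynomial $P(v,\dots,v)$ along the geodesic flow
and show that it remains invariant under parallel transport. The use of such
invariant functions on the tangent bundle, together with the Berger--Simons
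theorem, is borrowed from Ballmann's proof of rank rigidity in nonpositive
curvature \cite{Ba}.

Section~\ref{S:pre} fixes notation. The doubling inequality is proved in
Section~\ref{S:estimates}, and is turned into a Harnack type inequality in
Section~\ref{S:harnack}. Sections~\ref{S:flats} and \ref{S:split} contain the
proof of Theorem~\ref{main}, and the latter ends with the two corollaries.

\section{Preliminaries}\label{S:pre}

\subsection{Ma--Trudinger--Wang curvature}\label{SS:MTW}

For $v\in T_{x}M$ in the injectivity domain, let $A_{x}(v)$ be the Hessian at $x$
of $c(\cdot,\exp_{x}v)$, and put
\[
B_{x}(v)=g_{x}-A_{x}(v).
\]
The condition $\MTW(0)$ is
\begin{equation}\label{eq:mtw}
\frac{d^{2}}{ds^{2}}\Big|_{s=0}B_{x}(v+s\eta)(\xi,\xi)\geq0
\qquad\text{whenever }\langle\xi,\eta\rangle=0.
\end{equation}
From now on we assume \eqref{eq:mtw} only for $(x,v)$ in some neighborhood of the
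zero section. This assumption passes to $\tilde M$, and the cut locus plays no
role.

Write $\gamma(t)=\exp_{x}(tv)$. The second variation formula gives
\begin{equation}\label{eq:index}
A_{x}(v)(\xi,\xi)=\min\Big\{\int_{0}^{1}|X'|^{2}-\langle R(X,\dot\gamma)\dot\gamma,X\rangle\,dt
\ :\ X(0)=\xi,\ X(1)=0\Big\},
\end{equation}
where the minimum is attained at a Jacobi field. Moreover
\begin{equation}\label{eq:gauss}
B_{x}(0)=0,\qquad B_{x}(v)(v,\cdot)=0.
\end{equation}
Since $B_{x}(v)(\xi,\xi)=\frac13\langle R(\xi,v)v,\xi\rangle+O(|v|^{3})$,
condition \eqref{eq:mtw} at $v=0$ says that $\sec\geq0$. The Jacobi operators are
therefore positive semidefinite. If $\Lambda$ bounds the sectional curvature at a
point, it follows that
\begin{equation}\label{eq:psd}
|R(a,b)b|^{2}\leq\Lambda|b|^{2}\langle R(a,b)b,a\rangle
\end{equation}
for all tangent vectors $a,b$ at that point.

\subsection{Parallel transport of planes}\label{SS:planes}

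Let $\V$ be the bundle of linear isometric embeddings $p:\R^{2}\to T_{x}M$,
$x\in M$, equipped with any Riemannian metric. For $u\in\R^{2}$, let $X_{u}$ be
the vector field on $\V$ whose value at $p$ is the horizontal lift of $pu$. It
depends linearly on $u$. We denote its flow at time $t$ by $\Phi_{tu}$. Thus
$\Phi_{tu}p$ is the parallel transport of $p$ along $t\mapsto\exp_{x}(t\,pu)$, and
it is defined for all $t$. We write $e_{1},e_{2}$ for the standard basis of
$\R^{2}$, $u\wedge v$ for the determinant, and $D_{r}$ for the closed disc of
radius $r$ about $0$.

Let $\kappa(p)\geq0$ be the sectional curvature of the plane $p(\R^{2})$. We need
two facts about $\sqrt{\kappa}$. First, a smooth nonnegative function satisfies
$|d\kappa|^{2}\leq C\kappa$ on compact sets, so
\begin{equation}\label{eq:lip}
\sqrt{\kappa}\ \text{ is locally Lipschitz on }\V.
\end{equation}
Second, by the structure equations $[X_{u},X_{v}]$ is the vertical field given by
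$-R(pu,pv)\circ p$. It involves only $R(pe_{1},pe_{2})pe_{2}$ and
$R(pe_{2},pe_{1})pe_{1}$. Hence, by \eqref{eq:psd}, on compact sets
\begin{equation}\label{eq:bracket}
|[X_{u},X_{v}]|\leq C\,|u\wedge v|\,\sqrt{\kappa}.
\end{equation}

\section{Estimates}\label{S:estimates}

In this section $\K\subset\V$ is an arbitrary compact set and $p\in\K$. The
constant $C$ and the small radius $r_{0}\in(0,1]$ may depend on $(M,g)$ and $\K$.
Constants denoted $C_{0}$ or $C_{1}$ are absolute. This distinction is what makes
$N$ universal. We set
\[
\varphi(u)=\Phi_{u}p,\qquad K(u)=\kappa(\varphi(u)),
\]
and consider the integrals of the curvature over segments and over discs,
\[
m(p,v)=\int_{0}^{1}(1-t)^{2}\kappa(\Phi_{tv}p)\,dt,\qquad
Q(p,r)=\int_{D_{r}}\kappa(\Phi_{u}p)\,du.
\]

\subsection{A monotonicity formula}

The next lemma is the only further use of \eqref{eq:mtw}. Its hypothesis says
that $v'$ lies in the open disc with diameter $[0,v]$.

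\begin{lemma}\label{L:mono}
If $|v|\leq r_{0}$ and $\langle v',v-v'\rangle>0$, then
\[
\langle v',v-v'\rangle\,m(p,v')\leq2\,\langle v,v-v'\rangle\,m(p,v).
\]
\end{lemma}

\begin{proof}
Let $x$ be the base point of $p$, and let $0<|w|\leq r_{0}$. By
\eqref{eq:gauss}, the quadratic form $\xi\mapsto B_{x}(pw)(p\xi,p\xi)$ on
$\R^{2}$ has $w$ in its kernel. So there is a number $b(w)$ such that
\[
B_{x}(pw)(p\xi,p\xi)=b(w)\,(\xi\wedge w)^{2}.
\]
We claim that
\begin{equation}\label{eq:bm}
m(p,w)\leq b(w)\leq2\,m(p,w).
\end{equation}
Take a unit vector $\xi\perp w$, and let $W$ be the parallel field along
$\gamma(t)=\exp_{x}(t\,pw)$ with $W(0)=p\xi$. A competitor in \eqref{eq:index} has
the form $X=(1-t)W+Y$ with $Y(0)=Y(1)=0$, and $\int|X'|^{2}=1+\int|Y'|^{2}$.
Therefore
\[
|w|^{2}b(w)=\max_{Y}\int_{0}^{1}\langle R(X,\dot\gamma)\dot\gamma,X\rangle-|Y'|^{2}\,dt.
\]
The choice $Y=0$ gives the lower bound. As the Jacobi operator is positive
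semidefinite, the integral is at most
\[
2|w|^{2}m(p,w)+\int_{0}^{1}2\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle-|Y'|^{2}\,dt.
\]
For small $r_{0}$ the last integral is nonpositive by the Poincar\'e inequality.
This proves \eqref{eq:bm}.

Now let $\eta=(v-v')/|v-v'|$, and write $v=z+\tau\eta$ and $v'=z+\tau'\eta$ with
$z\perp\eta$. By hypothesis $0<\tau'<\tau$, and $|z+s\eta|\leq r_{0}$ for
$0\leq s\leq\tau$. For a unit vector $\xi\perp\eta$, the function
\[
h(s)=B_{x}(p(z+s\eta))(p\xi,p\xi)
\]
is convex on $[0,\tau]$ by \eqref{eq:mtw}. Since $z$ is a multiple of $\xi$,
\eqref{eq:gauss} gives $h(0)=0$. Hence $h(s)/s=s\,b(z+s\eta)$ is nondecreasing,
and $\tau'b(v')\leq\tau b(v)$. Multiply by $|v-v'|$ and apply \eqref{eq:bm}.
\end{proof}

\subsection{Changing the base point}

We will apply Lemma~\ref{L:mono} at the frames $\varphi(u)$. The flows $\Phi$ do
not commute, but the error is bounded by the quantity that we are estimating.

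\begin{lemma}\label{L:commute}
\begin{itemize}
\item[(a)] Let $r\leq2r_{0}$, and let $\Omega\subset D_{r}$ be a convex set
containing $0$, $u$ and $u+v$. Then each of the two numbers
$\kappa(\Phi_{v}\varphi(u))$ and $K(u+v)$ is at most twice the other plus
$Cr^{2}\int_{\Omega}K$.
\item[(b)] If $K\equiv0$ on $\R^{2}$, then $\Phi_{v}\varphi(u)=\varphi(u+v)$ for
all $u,v\in\R^{2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $s,t\in[0,1]$ put $u_{s}=u+sv$, and let
\[
\Gamma(t,s)=\varphi(tu_{s}),\qquad W=\partial_{s}\Gamma-tX_{v}(\Gamma).
\]
Differentiating $\partial_{t}\Gamma=X_{u_{s}}(\Gamma)$ in $s$, we find in any
coordinate chart of $\V$ that
\begin{equation}\label{eq:W}
\partial_{t}W=DX_{u_{s}}\cdot W+t\,[X_{v},X_{u_{s}}](\Gamma),\qquad W(0,s)=0.
\end{equation}
In case (b) the bracket vanishes along $\Gamma$ by \eqref{eq:bracket}, so
$W\equiv0$. Then $s\mapsto\varphi(u_{s})$ is an integral curve of $X_{v}$, as
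asserted.

In case (a), if $r_{0}$ is small, all the curves involved lie in one of finitely
many fixed charts. From \eqref{eq:W} and \eqref{eq:bracket},
\[
|W(1,s)|\leq C\,|u\wedge v|\int_{0}^{1}t\sqrt{K(tu_{s})}\,dt.
\]
The curves $\varphi(u_{s})$ and $\Phi_{sv}\varphi(u)$ start at the same point,
and their velocities are $X_{v}+W(1,s)$ and $X_{v}$. The map
$(t,s)\mapsto tu_{s}$ parametrizes a triangle in $\Omega$ with Jacobian
$t|u\wedge v|$. So Gronwall's inequality and \eqref{eq:lip} give
\[
\Big|\sqrt{\kappa(\Phi_{v}\varphi(u))}-\sqrt{K(u+v)}\Big|
\leq C\int_{\Omega}\sqrt{K}\leq Cr\Big(\int_{\Omega}K\Big)^{1/2}.
\]
This implies (a).
\end{proof}

\subsection{The doubling inequality}

\begin{proposition}\label{P:doubling}
There are an absolute constant $C_{0}$ and an absolute integer $N_{0}$ such that,
if $r_{0}$ is small enough,
\begin{equation}\label{eq:doubling}
Q(p,r_{0})\leq C_{0}\Big(\frac{r_{0}}{r}\Big)^{N_{0}}Q(p,r)
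\qquad\text{for all }p\in\K,\ 0<r\leq r_{0}.
\end{equation}
\end{proposition}

\begin{proof}
We take $r_{0}$ so small that Lemma~\ref{L:mono} holds on the compact set of all
$\Phi_{u}p$ with $p\in\K$ and $|u|\leq1$. Put $\lambda=1+\frac1{400}$. Let
$\mathcal{E}=Cr^{2}Q(p,\lambda r)$ denote the error in Lemma~\ref{L:commute}(a)
for $\Omega=D_{\lambda r}$.

Fix an orthonormal basis $e,e'$ of $\R^{2}$, and set
\[
v=\frac{r}{4}e',\qquad v'=\frac{r}{8}e'+\frac{r}{16}e.
\]
Then $\langle v',v-v'\rangle=3r^{2}/256$ and $\langle v,v-v'\rangle=8r^{2}/256$.
Let $U$ be the set of $u$ such that $u$ and $u+v$ both lie in $D_{r}$. For
$u\in U$, Lemmas~\ref{L:mono} and \ref{L:commute} give
\[
m(\varphi(u),v')\leq6\,m(\varphi(u),v)\leq12\int_{0}^{1}K(u+tv)\,dt+6\mathcal{E}.
\]
Since $U+tv\subset D_{r}$ for $0\leq t\leq1$, we obtain
\begin{equation}\label{eq:upper}
\int_{U}m(\varphi(u),v')\,du\leq12\,Q(p,r)+6\pi r^{2}\mathcal{E}.
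\end{equation}

Next we show that the segments $[u,u+v']$ sweep out the set
\[
O_{e}=\{w\in D_{\lambda r}:|w-re|\leq r/200\}.
\]
The two points
\[
re-\tfrac12v'=r\big(\tfrac{31}{32}e-\tfrac1{16}e'\big),\qquad
re-\tfrac12v'+v=r\big(\tfrac{31}{32}e+\tfrac3{16}e'\big)
\]
have norm less than $0.987r$. If $w\in O_{e}$ and $|t-\frac12|\leq\frac1{20}$,
then $w-tv'$ is within $0.012r$ of the first point, because $|v'|<0.14r$. Hence
$w-tv'\in U$. By Lemma~\ref{L:commute},
\[
K(w)\leq2\kappa\big(\Phi_{tv'}\varphi(w-tv')\big)+\mathcal{E}.
\]
Integrate over these $w$ and $t$, and substitute $u=w-tv'$. The weight
$(1-t)^{2}$ is at least $\frac15$ in this range of $t$, so
\begin{equation}\label{eq:lower}
\int_{O_{e}}K\leq100\int_{U}m(\varphi(u),v')\,du+r^{2}\mathcal{E}.
\end{equation}

The annulus $D_{\lambda r}\setminus D_{r}$ is covered by an absolute number of
the sets $O_{e}$. Summing \eqref{eq:lower} over them and using \eqref{eq:upper},
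we arrive at
\[
Q(p,\lambda r)\leq C_{1}Q(p,r)+Cr^{4}Q(p,\lambda r).
\]
Decrease $r_{0}$ so that $Cr_{0}^{4}\leq\frac12$. Then
$Q(p,\lambda r)\leq C_{0}Q(p,r)$ for $r\leq r_{0}$, where $C_{0}=2C_{1}$.
Iteration gives \eqref{eq:doubling} for any integer $N_{0}$ with
$\lambda^{N_{0}}\geq C_{0}$.
\end{proof}

\section{A Harnack type inequality for the sectional curvature}\label{S:harnack}

We can now bound the curvature on an arbitrarily large disc by the curvature on
an arbitrarily short segment.

\begin{theorem}[Harnack type inequality]\label{harnack}
For every compact set $\K_{0}\subset\V$ and every $L>0$ there are $C$ and
$r_{0}>0$ such that
\[
\max_{|u|\leq L}\kappa(\Phi_{u}p)^{2}\leq C\,r^{-N_{0}}\max_{0\leq t\leq r}\kappa(\Phi_{te_{1}}p)
\]
for all $p\in\K_{0}$ and $0<r\leq r_{0}$.
\end{theorem}

\begin{proof}
Let $\K$ consist of all frames whose base point is within distance $L+1$ of a
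base point of $\K_{0}$. It is compact because $M$ is complete. Take $r_{0}$ as in
Section~\ref{S:estimates}, and write $a(q)=Q(q,r_{0})$.

\emph{Step 1.} If $q$ and $\Phi_{u}q$ lie in $\K$ and $|u|\leq r_{0}/2$, then
\begin{equation}\label{eq:step1}
a(\Phi_{u}q)\leq C\,Q(\Phi_{u}q,r_{0}/2)\leq C\,a(q).
\end{equation}
The first inequality is \eqref{eq:doubling}. The second follows by integrating
Lemma~\ref{L:commute}(a), with $\Omega=D_{r_{0}}$, over $v\in D_{r_{0}/2}$. Since
$t\mapsto\Phi_{tu}$ is a flow, a bounded number of applications of
\eqref{eq:step1} shows that $a(\Phi_{u}p)\leq C\,a(p)$ for $p\in\K_{0}$ and
$|u|\leq L$.

\emph{Step 2.} By \eqref{eq:lip}, there is $\epsilon>0$ such that
$\kappa(\Phi_{u}q)\geq\kappa(q)/4$ for $q\in\K$ and
$|u|\leq\epsilon\sqrt{\kappa(q)}$. We may assume that this radius is at most
$r_{0}$. Hence $\kappa(q)^{2}\leq C\,a(q)$. Together with Step 1, this gives
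\begin{equation}\label{eq:step2}
\max_{|u|\leq L}\kappa(\Phi_{u}p)^{2}\leq C\,a(p).
\end{equation}

\emph{Step 3.} Let $\mu=\max_{0\leq t\leq r}\kappa(\Phi_{te_{1}}p)$ and
$v=re_{1}$. If $|v'-v/2|\leq r/4$, then $\langle v',v-v'\rangle\geq3r^{2}/16$ and
$\langle v,v-v'\rangle\leq3r^{2}/4$. By Lemma~\ref{L:mono},
\[
m(p,v')\leq8\,m(p,v)\leq3\mu.
\]
Let $\Omega$ be the union of the segments $[0,v'/2]$ over all such $v'$. It is
the convex hull of $0$ and the disc of radius $r/8$ about $u_{0}=v/4$. Since
$t\leq2(1-t)^{2}$ on $[0,\frac12]$, integration in polar coordinates gives
$\int_{\Omega}K\leq Cr^{2}\mu$. Lemma~\ref{L:commute}(a) for this $\Omega$ then
yields
\[
Q(\varphi(u_{0}),r/8)\leq C\int_{\Omega}K\leq C\mu.
\]
By \eqref{eq:doubling}, $a(\varphi(u_{0}))\leq Cr^{-N_{0}}\mu$. Finally
$p=\Phi_{-u_{0}}\varphi(u_{0})$, so \eqref{eq:step1} gives
$a(p)\leq Cr^{-N_{0}}\mu$. Insert this in \eqref{eq:step2}.
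\end{proof}

\section{Proof of Theorem~\ref{main}: Flats and parallel tensors}\label{S:flats}

We prove the theorem with $N=N_{0}+4$.

\subsection{Flats}

Define $p\in\V$ by $pe_{1}=\dot\gamma(0)$ and $pe_{2}=E(0)$. The hypothesis of
(1) is that $\kappa(\Phi_{te_{1}}p)=O(t^{N})$. Letting $r\to0$ in
Theorem~\ref{harnack}, with $L$ arbitrary, we find that $K\equiv0$ on $\R^{2}$.
By Lemma~\ref{L:commute}(b), $\varphi(u+tv)=\Phi_{tv}\varphi(u)$. Project this
identity to $M$. It says that $u\mapsto\exp_{o}(pu)$ maps the line
$t\mapsto u+tv$ to the geodesic with initial velocity $\varphi(u)v$. This map is
thus a totally geodesic isometric immersion.

Suppose now that a Jacobi field $J$ is parallel on an interval. Its tangential
part is then parallel everywhere, so we may assume that $J$ is normal and
nonzero. On the interval $R(J,\dot\gamma)\dot\gamma=0$, so $\dot\gamma$ and $J$
are tangent to a flat. The parallel field which agrees with $J$ on the interval
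is therefore a Jacobi field on all of $\R$, and it must equal $J$. This proves
(1).

\subsection{Parallel tensors}

Let $P$ be as in (2), and put $\ell=N+4k=N_{0}+4(k+1)$. Let $U$ be the open ball
of radius $\inj(o)$ about $o$. Extend $P$ to a smooth tensor field $\hat P$ on
$U$ by parallel transport along the geodesics from $o$. The main point is to show
that
\begin{equation}\label{eq:goal}
\nabla\hat P=0\quad\text{on }U.
\end{equation}

In a radially parallel frame $\hat P$ has constant components, and the radial
derivatives at $o$ of the components of $R$ are components of the tensors
$\nabla^{j}R$. The hypothesis and Taylor's theorem give the first of the
estimates
\begin{equation}\label{eq:jet}
|R\cdot\hat P|(x)=O(\dist(o,x)^{\ell}),\qquad
|\nabla\hat P|(x)=O(\dist(o,x)^{\ell}).
\end{equation}
The second follows by integrating
$\nabla_{t}\nabla_{s}\hat P=R(\partial_{t},\partial_{s})\cdot\hat P$ in $t$ along
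the surfaces $\exp_{o}(t(v+sw))$.

Define $f:TU\to\R$ by $f(x,v)=\hat P_{x}(v,\dots,v)$, and let $F(x,v)\in T_{x}M$
be its gradient in $v$. Then
\begin{equation}\label{eq:RP}
(R(X,Y)\cdot\hat P)(v,\dots,v)=-\langle R(X,Y)v,F(x,v)\rangle.
\end{equation}
If $F(o,v)$ is a multiple of $v$ for every $v\neq0$, then $f(o,\cdot)$ is
constant on spheres. In that case $P$ is invariant under $O(T_{o}M)$, and there
is nothing to prove. Otherwise, as $F(o,\cdot)$ is a polynomial, $v_{0}$ and
$F(o,v_{0})$ are linearly independent for a dense set of $v_{0}\in T_{o}M$. Fix
such a vector with $|v_{0}|<\inj(o)$. For \eqref{eq:goal} it suffices to show
that $\nabla\hat P=0$ at $\exp_{o}v_{0}$. Let $\mathcal{N}\subset TU$ be a small
neighborhood of $(o,v_{0})$. All the estimates below are uniform on
$\mathcal{N}$.

\emph{Step 1: a parallel field which is almost a Jacobi field.} For
$(x,v)\in\mathcal{N}$ put $\delta=\dist(o,x)$ and $\sigma(t)=\exp_{x}(tv)$. Let
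$Z$ be the parallel field along $\sigma$ with $Z(0)=F(x,v)$. We claim that
\begin{equation}\label{eq:almost}
|R(Z,\dot\sigma)\dot\sigma|\leq C\delta^{k+1}\qquad\text{on }[0,1].
\end{equation}
By continuity we may assume that $\delta>0$. Consider the initial arc of $\sigma$
of length $\delta$. There \eqref{eq:jet} gives
$Z-F(\sigma,\dot\sigma)=O(\delta^{\ell})$, and then \eqref{eq:jet} and
\eqref{eq:RP} give $\langle R(Z,\dot\sigma)\dot\sigma,Z\rangle=O(\delta^{\ell})$.
The vectors $v$ and $F(x,v)$ are uniformly independent on $\mathcal{N}$, so
$\sec(\dot\sigma,Z)=O(\delta^{\ell})$ on this arc. Apply Theorem~\ref{harnack},
with $r=\delta$, to the frame obtained by orthonormalizing $v,F(x,v)$. It shows
that
\[
\sec(\dot\sigma,Z)^{2}\leq C\delta^{\ell-N_{0}}=C\delta^{4(k+1)}\qquad\text{on }[0,1].
\]
Now \eqref{eq:almost} follows from \eqref{eq:psd}.

\emph{Step 2: transport by the geodesic flow.} Let $G_{t}$ be the geodesic flow.
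For $0\leq t\leq1$ define the smooth function
\[
f_{t}=f\circ G_{-t}\qquad\text{on }G_{t}(\mathcal{N}).
\]
For $\xi\in T_{y}M$, let $\mathcal{H}_{\xi}$ denote differentiation along the
horizontal lift of $\xi$ to $TM$. At a point $(y,z)\in TM$ we have
\begin{equation}\label{eq:hor}
\mathcal{H}_{\xi}f=(\nabla_{\xi}\hat P)(z,\dots,z),\qquad
\partial_{t}f_{t}=-\mathcal{H}_{z}f_{t}.
\end{equation}
Let $(y,z)=G_{t}(x,v)$, and let $J$ be the Jacobi field along $\sigma$ with
$J(t)=\xi$ and $J'(t)=0$. The differential of $G_{-t}$ sends the horizontal lift
of $\xi$ to the vector with horizontal part $J(0)$ and vertical part $J'(0)$.
Since $Z$ is parallel and $J'(t)=0$, we get
\begin{align*}
\mathcal{H}_{\xi}f_{t}(y,z)
&=(\nabla_{J(0)}\hat P)(v,\dots,v)+\langle Z(0),J'(0)\rangle\\
&=(\nabla_{J(0)}\hat P)(v,\dots,v)+\int_{0}^{t}\langle R(Z,\dot\sigma)\dot\sigma,J\rangle\,ds.
\end{align*}
By \eqref{eq:jet} and \eqref{eq:almost},
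\begin{equation}\label{eq:Hf}
|\mathcal{H}_{\xi}f_{t}|\leq C\,|\xi|\,\dist(o,x)^{k+1}\qquad\text{at }G_{t}(x,v).
\end{equation}

\emph{Step 3: comparison with a polynomial.} Let $(v,w)\in T_{o}M\times T_{o}M$
be close to $(v_{0},0)$. Put $y(t)=\exp_{o}(tv)$, and let $z(t)$ be the parallel
transport of $v+w$ along this geodesic. When $w=0$ we have
$G_{-t}(y(t),z(t))=(o,v)$. So in general $G_{-t}(y(t),z(t))$ lies in
$\mathcal{N}$, and its base point is at distance $O(|w|)$ from $o$. Also
$|\dot y-z|=|w|$. From \eqref{eq:hor} and \eqref{eq:Hf},
\[
\frac{d}{dt}f_{t}(y(t),z(t))=\mathcal{H}_{\dot y-z}f_{t}=O(|w|^{k+2}).
\]
On the other hand $f(y(t),z(t))$ is constant, by the definition of $\hat P$, and
$f_{0}=f$. Hence
\[
(f_{1}-f)(y(1),z(1))=O(|w|^{k+2}).
\]
The map $(v,w)\mapsto(y(1),z(1))$ is a smooth coordinate system on $TU$ near
$G_{1}(o,v_{0})$. The last estimate says that the smooth function $f_{1}-f$
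vanishes along $\{w=0\}$ together with its derivatives of order at most $k+1$.
Its first derivatives are therefore $O(|w|^{k+1})$. Using \eqref{eq:hor} and
\eqref{eq:Hf} once more, we conclude that for $\xi\in T_{y(1)}M$,
\[
(\nabla_{\xi}\hat P)(z(1),\dots,z(1))=O(|w|^{k+1}).
\]
For fixed $v$ and $\xi$, the left side is a polynomial in $w$ of degree at most
$k$. It must vanish identically. As $\nabla_{\xi}\hat P$ is symmetric, it is zero
at $y(1)$. This proves \eqref{eq:goal}.

\emph{Step 4: continuation.} We work on $\tilde M$. A symmetric tensor field
which is parallel near a point $o'$ is annihilated by every $\nabla^{j}R$ at
$o'$. By \eqref{eq:goal}, applied at $o'$, its germ extends to a parallel field
on the ball of radius $\inj(o')$. The injectivity radius has a positive lower
bound on any compact path, so the germ of $\hat P$ can be continued along every
path. A parallel field on a connected open set is determined by its value at one
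point, so the monodromy theorem applies. Since $\tilde M$ is simply connected, we
obtain a global parallel field. This proves (2).

\section{Proof of Theorem~\ref{main}: Splitting and its consequences}\label{S:split}

\subsection{Splitting along a geodesic}

Assume the hypotheses of (3), with $\sec\leq\Lambda$, $\Lambda>0$, and put
$e=\dot\gamma(0)$. Since $\sec\geq0$, every parallel unit normal field $E$ along
$\gamma$ satisfies $\sec(\dot\gamma,E)=O(t^{N})$. By (1), every plane containing
$e$ exponentiates to a flat. Define
\[
\Psi(t,w)=\exp_{o}(te+w),\qquad t\in\R,\quad w\perp e,\quad|w|<\pi/\sqrt{\Lambda}.
\]
Three facts can be read off inside the flats. The curves $t\mapsto\Psi(t,w)$ are
unit speed geodesics. We have $\Psi(t,w)=\exp_{\gamma(t)}w(t)$, where $w(t)$ is
the parallel transport of $w$ along $\gamma$. Finally, $T=\partial_{t}\Psi$ is a
parallel Jacobi field along the geodesic $s\mapsto\Psi(t,sw)$.

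Let $w'\perp e$ be nonzero, and let $J$ be the Jacobi field along the latter
geodesic with $J(0)=0$ and $J'(0)=w'(t)$. Then $J(1)=d\Psi(0,w')$, and this is
nonzero by Rauch's theorem. The function $\langle J,T\rangle$ is affine in $s$,
and both it and its derivative vanish at $s=0$. So $J(1)\perp T$. It follows that
$\Psi$ is a local diffeomorphism and that
\[
\Psi^{*}g=dt^{2}+g_{t}
\]
for a family of metrics $g_{t}$ on a ball, defined for all $t\in\R$.

We finish with the usual Riccati argument. Let $\mathcal{S}$ be the shape
operator of the slices $\{t=\text{const}\}$, and let $h=\tr\mathcal{S}$. Along
each $t$-line,
\[
h'=-\tr\mathcal{S}^{2}-\Ric(T,T)\leq-\frac{h^{2}}{n-1}.
\]
A solution of this inequality which is nonzero somewhere blows up in finite
forward or backward time. Hence $h\equiv0$, and so $\mathcal{S}\equiv0$. Thus
$dt$ is a parallel one-form near $o$. By (2) it extends to $\tilde M$, and the de
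Rham decomposition theorem gives $\tilde M=\R\times M'$. The proof of
Theorem~\ref{main} is complete. \qed

\subsection{Products and symmetric spaces}

\begin{proof}[Proof of Corollary~\ref{C:jet}]
The tensor $(\nabla^{j}R)_{o}$ depends only on the $(j+2)$-jet of the metric. Let
$P$ be a symmetric $k$-tensor field, $k\leq8$, which is parallel for $g_{0}$ near
$o$. Since $N+4k+2\leq N+34$, its value at $o$ satisfies the hypothesis of
Theorem~\ref{main}(2) for $g$. It is therefore fixed by the holonomy group
$\mathrm{Hol}(\tilde M)$.

For (1), take $P$ to be the metric of one factor, and apply the de Rham theorem.

For (2), we first apply the same observation to the parallel one-forms of the
Euclidean factor of $S$ and to the metrics of its irreducible factors $S_{i}$.
This gives a splitting $\tilde M=\R^{d}\times\prod_{i}M_{i}$, where $M_{i}$ has
the same tangent space and curvature tensor at the base point as $S_{i}$. The
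holonomy algebra of $S_{i}$ is spanned by its curvature endomorphisms, so it is
contained in that of $M_{i}$. In particular $\mathrm{Hol}(M_{i})$ is irreducible.

By Chevalley's restriction theorem \cite[Chapter II]{He}, the graded algebra of
polynomials invariant under $\mathrm{Hol}(S_{i})$ is isomorphic to the algebra of
invariants of the Weyl group of $S_{i}$. An irreducible Weyl group of rank at
least two has a basic invariant of degree $k$ with $3\leq k\leq8$. Indeed, one
can take $k=3$ in type $A$, $k=4$ in types $B$, $C$ and $D$, $k=5$ for $E_{6}$,
$k=6$ for $G_{2}$, $F_{4}$ and $E_{7}$, and $k=8$ for $E_{8}$. The corresponding
parallel symmetric tensor on $S_{i}$ is not constant on the unit sphere, and it
is fixed by $\mathrm{Hol}(M_{i})$. So $\mathrm{Hol}(M_{i})$ is not transitive on
the unit sphere.

The Berger--Simons theorem \cite{Si} states that a Riemannian manifold whose
restricted holonomy group is irreducible and not transitive on the unit sphere is
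locally symmetric. Hence $M_{i}$ is a simply connected symmetric space with the
same curvature tensor as $S_{i}$, and the two are isometric.
\end{proof}

\subsection{Metrics with discontinuous optimal maps}

\begin{proof}[Proof of Corollary~\ref{C:fail}]
In each case we assume $\MTW(0)$ and reach a contradiction. The statement about
optimal maps is then Loeper's theorem, quoted in the introduction.

(1) On some nonempty open set, the kernel $\mathcal{D}$ of the Ricci tensor has
constant positive rank. Let $E\in\mathcal{D}$. Every plane containing $E$ has
zero curvature, so $R(E,X)X=0$ for all $X$ by \eqref{eq:psd}. Thus
$\langle R(E,X)Y,Z\rangle$ is alternating in $X,Y,Z$, and it vanishes by the
first Bianchi identity. So $\mathcal{D}$ is the nullity distribution of $R$. For
sections $E,E'$ of $\mathcal{D}$, the second Bianchi identity gives
\[
R(X,Y)\nabla_{E}E'=-(\nabla_{E}R)(X,Y)E'
=(\nabla_{X}R)(Y,E)E'+(\nabla_{Y}R)(E,X)E'=0.
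\]
This recovers the classical fact that $\mathcal{D}$ is integrable with totally
geodesic leaves. Along a geodesic segment in a leaf,
$\Ric(\dot\gamma,\dot\gamma)=0$. By Theorem~\ref{main}(3), $\tilde M$ is
noncompact, although $M$ is closed and $\pi_{1}(M)$ is finite.

(2) These metrics are made by gluing two disc bundles along a product collar,
possibly followed by taking a product with another manifold and a quotient by a
group which acts trivially on the collar parameter. Each of them therefore has an
open subset isometric to a product with an interval, and (1) applies.

(3) In proving that these manifolds have no real analytic invariant metric with
$\sec\geq0$, Verdiani and Ziller \cite[Theorem C and Section 4]{VZ} establish the
following. For every smooth invariant metric with $\sec\geq0$, there is a Jacobi
field along a geodesic normal to the orbits which is parallel on an interval but
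not along the whole geodesic. This contradicts Theorem~\ref{main}(1).
\end{proof}

\end{document}
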